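# Localization at all energies and arbitrarily weak disorder for two-dimensional Anderson models with a Cauchy component

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Anderson model on $\mathbb Z^2$ with Cauchy potential has exponential dynamical localization at all energies, for every positive disorder strength. The same holds after adding an arbitrary independent i.i.d. potential. As a consequence, a Baire-generic bounded single-site density gives pure point spectrum at every coupling constant. For the models with a Cauchy component we also prove a diffusive upper bound on transport, in every dimension and for all times.

## 1. Introduction

The scaling theory of Abrahams, Anderson, Licciardello and Ramakrishnan [1] predicts that the two-dimensional Anderson model is localized at every energy, however weak the disorder. For uniformly distributed potentials this is Problem 2 in Simon's list [2].

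In dimension $d\ge2$, localization is known at large disorder and near spectral edges, by work of Fröhlich–Spencer [3], Aizenman–Molchanov [4] and others; see [5]. Hamza, Joye and Stolz [6] proved dynamical localization in the same regimes for unitary Anderson models. Edge localization is now known even for Bernoulli potentials [7, 8]. In the bulk at weak disorder, the known results give diffusion up to finite, disorder-dependent times [9, 10]. Complete localization in $d=2$ is described as open in [8, 11].

We study
$$H=A+U+V\quad\text{on }\ell^2(\mathbb Z^d).$$
Here $A$ is the adjacency operator, and the $V_x$ are i.i.d. with Cauchy density $\lambda/\pi(v^2+\lambda^2)$. The $U_x$ are i.i.d., independent of $V$, with an arbitrary law $\mu$ on $\mathbb R$. The case $U=0$ is the Lloyd model. We write $H_\Omega$ for the restriction to $\Omega$.

**Theorem 1.** *Let $d=2$ and $\lambda>0$. There are $C,\gamma>0$, depending only on $\lambda$, such that the following hold for every $\mu$.*

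*(a) For all finite $\Omega\subset\mathbb Z^2$, $x,y\in\Omega$ and $E\in\mathbb R$,*
$$\mathbb E\,|(H_\Omega-E)^{-1}(x,y)|^{1/2}\le C\exp\big(-\gamma\min\{|x-y|,\operatorname{dist}(x,\Omega^c)\}\big).$$

*(b) For every bounded open interval $I$, with the supremum over Borel functions,*
$$\mathbb E\sup_{|f|\le1}|\langle\delta_x,f(H)1_I(H)\delta_y\rangle|\le C(1+|I|)e^{-\gamma|x-y|}.$$

*(c) Almost surely, $H$ has pure point spectrum and a complete set of exponentially decaying eigenfunctions.*

*If $\mu$ has a finite moment of some positive order, then also $\mathbb E\sup_t|\langle\delta_x,e^{-itH}\delta_y\rangle|\le C'e^{-\gamma'|x-y|}$ for some $C',\gamma'>0$.*

**Theorem 2.** *For all $d\ge1$, $\lambda>0$, $\mu$ and $t\in\mathbb R$,*
$$\mathbb E\sum_x|x|^2|\langle\delta_x,e^{-itH}\delta_0\rangle|^2\le 15\,d\,|t|/\lambda .$$

For these laws, this is the upper-bound half of the quantum diffusion conjecture [2, Problem 3].

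**Corollary 3.** *Let $\mathcal D_b$ be the complete metric space of probability densities bounded by $b$, with the $L^1$ metric. It contains a dense $G_\delta$ set of densities $\rho$ with the following property. If the $\omega_x$ are i.i.d. with density $\rho$, then for every $\beta>0$ the operator $A+\beta\omega$ on $\ell^2(\mathbb Z^2)$ almost surely has pure point spectrum with exponentially decaying eigenfunctions.*

We do not treat the uniform, Gaussian or Bernoulli laws themselves, and we do not obtain the predicted size of the localization length.

**Method.** At fixed energy, a Cayley transform turns $H$ into a unitary Anderson model of the type studied in [6], with uniform phases and a symmetric unitary factor. We attach a lead to every site and replace the leads one at a time by random phases. Each replacement can only lower the mean conductance (Section 2). In two dimensions, a sufficiently large change of scale lowers it by a definite amount, unless it is already small (Sections 3 and 4). Small conductance at one scale implies localization (Section 5).

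The correspondence between Cauchy variables and uniform phases goes back to Fishman, Grempel and Prange [12]. The equivalence of one uniform phase with one single-channel voltage probe, which underlies Lemma 4, is known in mesoscopic physics [13]. Similarities between the Lloyd model and the $\mathbb H^{2|2}$ model are studied in [14]. Section 5 adapts the finite-volume criteria of [15] and the dimension-free averaging bounds of [16].

Throughout, $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

## 2. Unitary networks

A *network* is a symmetric unitary matrix $S$ indexed by a finite set of *ports*. For a real function $h$ on the ports, put
$$c_{xy}=|S_{xy}|^2,\qquad m_x=\sum_{y\ne x}c_{xy}=1-|S_{xx}|^2,\qquad \mathcal E(h)=\tfrac12\sum_{x,y}c_{xy}(h_x-h_y)^2 .$$

To *close* a set $W$ of ports, with complement $R$, take a diagonal matrix $\zeta$ of independent uniform phases on $W$ and form
$$S^W=S_{RR}+S_{RW}\,\zeta(1-S_{WW}\zeta)^{-1}S_{WR}.\tag{1}$$
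The inverse exists almost surely, because the determinant is a nonzero polynomial in $\zeta$. The matrix $S^W$ is symmetric, since its middle factor equals $(\zeta^{-1}-S_{WW})^{-1}$.

Each $\alpha\in\mathbb C^R$ has a unique extension $\tilde\alpha$ with $\tilde\alpha_w=\zeta_w(S\tilde\alpha)_w$ on $W$, and $S^W\alpha=(S\tilde\alpha)|_R$. This shows that $S^W$ is unitary. It also shows that closing the ports of $W$ one at a time, in any order, gives the same matrix.

We use primes for quantities after closing a single port $w$, and write $k=S_{ww}$ and $m=m_w$. Then
$$S'_{xy}=S_{xy}+\xi S_{xw}S_{wy},\qquad \xi=\frac{\zeta_w}{1-k\zeta_w}.\tag{2}$$
If $m=0$, the port is simply deleted, and all terms with $m$ in a denominator are omitted. If $m>0$, the geometric series gives
$$\mathbb E\xi=0,\qquad \mathbb E|\xi|^2=1/m,\qquad |\xi|\le 2/m.\tag{3}$$

**Lemma 4.** *For $x,y\neq w$ we have $\mathbb Ec'_{xy}=c_{xy}+c_{xw}c_{yw}/m$. Moreover,*
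$$\mathbb E\,\mathcal E'(h)=\mathcal E(h)-\frac1m\Big(\sum_xc_{xw}(h_x-h_w)\Big)^2.\tag{4}$$

*Proof.* The first claim follows from (2) and (3). For the second, normalize $h_w=0$. Deleting $w$ removes energy $\sum_xc_{xw}h_x^2$. The added conductances contribute $\sum_xc_{xw}h_x^2-m^{-1}(\sum_xc_{xw}h_x)^2$. ∎

Now designate a set $B$ of ports as *removable*. Define the *mass* and the *loss* by
$$N=\sum_{w\in B}m_w,\qquad Z(h)=\mathcal E_S(h)-\mathbb E\,\mathcal E_{S^B}(h).$$
When a removable port is closed, it is deleted from $B$.

Close removable ports one at a time, by any rule that does not look at unused phases, until a stopping time $\tau$. Since $S^B$ does not depend on the order, Lemma 4 gives
$$Z(h)=\mathbb E\sum_{\text{steps up to }\tau}\frac1{m}\Big(\sum_xc_{xw}(h_x-h_w)\Big)^2+\mathbb EZ_\tau(h).\tag{5}$$
Thus $\mathcal E(h)$ and $Z(h)$ are both nonnegative supermartingales.

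Lemma 4 also gives $\mathbb Em'_x\le m_x$, and (2) gives $|m'_x-m_x|\le2|\xi|c_{xw}$. Hence
$$\mathbb EN'\le N-m,\qquad N-5\le N'\le N+4.\tag{6}$$

## 3. A definite loss of energy

Give each port a position $X_x=(X^1_x,X^2_x)\in[0,1]^2$. Write
$$\mathcal E(X)=\sum_i\mathcal E(X^i),\qquad Z(X)=\sum_iZ(X^i),\qquad \mathcal F=\tfrac12\sum_{i,x,y}c_{xy}(X^i_x-X^i_y)^4 .$$
For $j=1,2,3$, let $\square_j$ be the closed square with centre $(\frac12,\frac12)$ and side $j/5$. Fix a nonzero smooth real function $g$, radial about this centre and supported in $\square_1$.

**Proposition 5.** *For all $K\ge1$ and $a>0$ there is $\delta>0$ with the following property. Suppose that all ports positioned in $\square_3$ are removable, and that*
$$\mathcal E(X)\le K,\qquad \mathcal E(g\circ X)\ge a,\qquad \mathcal F\le\delta .$$
*Then $Z(X)\ge\delta$.*

It is essential that $\delta$ does not depend on the number of ports. We first reduce to bounded mass by choosing the order of closing adaptively.

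**Lemma 6.** *Let $K\ge1$, $M\ge10$ and $\mathcal E(X)\le K$. There are a closing rule and a stopping time $\tau$ such that $\mathbb P(N_\tau>M)\le\frac14$ and, for every smooth $\varphi:\mathbb R^2\to\mathbb R$,*
$$\mathbb E\,|\mathcal E_\tau(\varphi\circ X)-\mathcal E(\varphi\circ X)|\le C_\varphi\big(Z(X)+K^2M^{-1/2}\big).$$

*Proof.* Stop as soon as $N\le M$ or $\mathcal E(X)>4K$. The second alternative has probability at most $\frac14$, because $\mathcal E(X)$ is a supermartingale.

Until then, close a removable port with $m_w>0$ that minimizes
$$v_w=m_w^{-1}\sum_xc_{xw}|X_x-X_w|^2 .$$
Since $\sum_{w\in B}m_wv_w\le2\mathcal E(X)$, the minimum $v$ is at most $8K/N$.

By (6) and Jensen's inequality, each step satisfies
$$\mathbb E[1/N']\ge 1/(N-m)\ge 1/N+m/N^2 .$$
If any step is taken, then $N_\tau\ge M/2$. Summing over the steps gives $\mathbb E\sum m/N^2\le2/M$, and therefore
$$\mathbb E\sum_{\text{steps}}mv^2\le128K^2/M.\tag{7}$$

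Consider one step. Put $h=\varphi\circ X-\varphi(X_w)$ and $q=\sum_xc_{xw}h_x^2\le C_\varphi mv$. By Taylor's formula, the mean decrease in (4) is at most
$$C_\varphi\Big(\frac1m\Big|\sum_xc_{xw}(X_x-X_w)\Big|^2+mv^2\Big).$$
By (5) and (7), the expected sum of these decreases is at most $C_\varphi(Z(X)+K^2/M)$.

To bound the fluctuations, use (2) to write
$$\mathcal E'(h)-\mathcal E(h)=-q+\operatorname{Re}\Big(\xi\sum_{x,y\ne w}\overline{S_{xy}}S_{xw}S_{yw}(h_x-h_y)^2\Big)+\frac{|\xi|^2}2\sum_{x,y\ne w}c_{xw}c_{yw}(h_x-h_y)^2 .$$
The last term is at most $|\xi|^2mq\le2|\xi|q$.

In the middle sum, expand $(h_x-h_y)^2$. Orthogonality of rows gives $\sum_{y\ne w}\overline{S_{xy}}S_{yw}=-k\overline{S_{xw}}$, so the $h_x^2$ and $h_y^2$ terms each have modulus at most $q$. The mixed term has modulus at most $2q$, because $\|S\|=1$.

Thus $|\mathcal E'(h)-\mathcal E(h)|\le(1+6|\xi|)q$. By (3), the conditional variance of the step is at most $C_\varphi mv^2$. By (7), the martingale part of the stopped process has $L^2$ norm at most $C_\varphi KM^{-1/2}$. ∎

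For $h$ with values in $[0,1]$, define the Hermitian matrix
$$J=S^*hS-h=S^*[h,S],$$
and set
$$\Phi_1=\sum_x|J_{xx}|,\qquad \Phi_2=\sum_{x,y}|S_{xy}||J_{xy}|,\qquad \Phi_3=\sum_{x,y,w}|S_{xw}||S_{wy}||J_{xy}| .$$
In these three sums, the indices are **distinct elements of $B$**.

We have $J_{xx}=\sum_yc_{xy}(h_y-h_x)$ and $\|J\delta_x\|^2=\sum_yc_{xy}(h_y-h_x)^2\le m_x$. Hence $\Phi_1\le N$ and, by Cauchy–Schwarz, $\Phi_2\le N$.

**Lemma 7.** *For $j=1,2,3$, $M\ge1$ and $\varepsilon>0$, there is $f_j(M,\varepsilon)>0$ such that $N\le M$ and $\Phi_j\ge\varepsilon$ imply $Z(h)\ge f_j(M,\varepsilon)$.*

*Proof.* **Step 1: the case $j=1$.** Let $s_x=\operatorname{sign}J_{xx}$ on $B$, and $s_x=0$ elsewhere. The energy of $S^B$ does not depend on the values of $h$ on $B$. So for every real $t$,
$$\mathbb E\,\mathcal E_{S^B}(h)\le\mathcal E(h+ts)\le\mathcal E(h)-2t\Phi_1+2t^2N .$$
Optimizing in $t$ gives
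$$\Phi_1^2\le2NZ(h).\tag{8}$$

**Step 2: closing one port converts $\Phi_{j+1}$ into $\Phi_j$.** Close $w\in B$ with $m>0$, and write
$$\xi=\frac{\bar k+e^{i\theta}}m,\qquad e^{i\theta}=\frac{\zeta_w-\bar k}{1-k\zeta_w}.$$
Let $\langle\cdot\rangle_w$ denote the average over *uniform* $\theta$. The derivative of $\theta$ with respect to $\arg\zeta_w$ is $m/|1-k\zeta_w|^2\le4/m$. Hence
$$\text{the true law of }\theta\text{ dominates }m/4\text{ times the uniform law.}\tag{9}$$
We claim that, for an absolute constant $c_0\in(0,1]$,
$$\sum_{w\in B}m_w\langle\Phi_j'\rangle_w\ge c_0(\Phi_{j+1}-\Phi_1),\qquad j=1,2.\tag{10}$$

The extension $\tilde\alpha$ of Section 2 satisfies $|\tilde\alpha_w|=|(S\tilde\alpha)_w|$, so $\langle\alpha,J'\alpha\rangle=\langle\tilde\alpha,J\tilde\alpha\rangle$. The extension of $\delta_x$ is $\delta_x+\xi S_{wx}\delta_w$. By polarization,
$$J'_{xy}=J_{xy}+\xi S_{wy}J_{xw}+\overline{\xi S_{wx}}\,J_{wy}+|\xi|^2\,\overline{S_{wx}}S_{wy}J_{ww}.\tag{11}$$
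Both $S'_{xy}$ and $J'_{xy}$ are trigonometric polynomials in $\theta$ of degree at most one.

The coefficient of $e^{i\theta}$ in $J'_{xx}$ is $S_{wx}J_{xw}/m+kc_{xw}J_{ww}/m^2$. Therefore
$$m\langle|J'_{xx}|\rangle_w\ge|S_{xw}||J_{xw}|-c_{xw}|J_{ww}|/m .$$
Summing over $x$ and $w$ proves (10) for $j=1$.

By compactness, there is $c_0\in(0,1]$ such that $\langle|pq|\rangle\ge c_0\|p\|_\infty\|q\|_\infty$ for all trigonometric polynomials $p,q$ of degree at most one. By (2), (3) and (11),
$$\|S'_{xy}\|_\infty\ge\frac{|S_{xw}S_{wy}|}m,\qquad \|J'_{xy}\|_\infty\ge|\mathbb EJ'_{xy}|\ge|J_{xy}|-\frac{|S_{xw}S_{wy}||J_{ww}|}m .$$
Thus
$$m\langle|S'_{xy}J'_{xy}|\rangle_w\ge c_0\big(|S_{xw}S_{wy}J_{xy}|-c_{xw}c_{yw}|J_{ww}|/m\big).$$
Summing over $x,y,w$ proves (10) for $j=2$.

**Step 3: persistence for a short time.** Close each removable port at an independent exponential time of rate one. Condition on the set $W$ closed by time $t$, and let $R$ be its complement.

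By (2) and (3), $\mathbb ES^W=S_{RR}$. Unitarity then gives
$$\mathbb E\|S^W-S_{RR}\|_2^2=|R|-\|S_{RR}\|_2^2=\|S_{WR}\|_2^2\le\sum_{w\in W}m_w .$$
The matrix $J^W$ associated with $S^W$ satisfies
$$\|J^W-J_{RR}\|_2\le2\|S^W-S_{RR}\|_2+\|S_{WR}\|_2 .$$
The entries of $J$ with an index in $W$ have squared moduli summing to at most $2\sum_{w\in W}m_w$. The same holds for the off-diagonal entries of $S$.

Let $\hat S_t$ be the off-diagonal part of the network at time $t$, and $\hat J_t$ its matrix $J$. Restrict both to the remaining removable ports and extend them by zero to $B\times B$. Averaging over $W$ gives
$$\mathbb E\big(\|\hat S_t-\hat S_0\|_2^2+\|\hat J_t-\hat J_0\|_2^2\big)\le CtN .$$
We have $\|\hat S_0\|_2^2,\|\hat J_0\|_2^2\le N$. By Cauchy–Schwarz, $\Phi_2$ and $\Phi_3$ are Lipschitz functions of $(\hat S,\hat J)$ on Hilbert–Schmidt balls, with constants independent of the dimension. Also $\mathbb EN_t\le N$.

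Now let $j\in\{1,2\}$, and suppose that initially $N\le M$ and $\Phi_{j+1}\ge\varepsilon$. Call a state *good* if its mass is at most $8M$ and $\Phi_{j+1}\ge\varepsilon/2$. By Markov's inequality, there is $t_0=t_0(M,\varepsilon)>0$ such that, for each $t\le t_0$, the state at time $t$ is good with probability at least $\frac34$.

**Step 4: induction from $j$ to $j+1$.** Put
$$\varepsilon'=\frac{c_0\varepsilon}{64M},\qquad f=\min\Big\{f_j(8M+4,\varepsilon'),\ \frac{\varepsilon^2}{256M}\Big\}.$$
Consider a good state with $Z(h)<f$. By (8) it has $\Phi_1\le\varepsilon/4$, so the left side of (10) is at least $c_0\varepsilon/4$.

Outcomes with $\Phi_j'<\varepsilon'$ contribute at most $c_0\varepsilon/8$ to that sum. All outcomes satisfy $\Phi'_j\le N'\le8M+4$. Hence
$$\sum_{w}m_w\big\langle 1_{\{\Phi'_j\ge\varepsilon'\}}\big\rangle_w\ge\frac{c_0\varepsilon}{8(8M+4)}=:4r .$$
By (9) and the induction hypothesis, the process jumps from this state into $\{Z(h)\ge f\}$ at rate at least $r$.

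If initially $Z(h)\ge f$, we are done. Otherwise let $p$ be the probability of entering $\{Z(h)\ge f\}$ by time $t_0$. At each $t\le t_0$, with probability at least $\frac34-p$, the state is good and no entrance has yet occurred. So $p\ge rt_0(\frac34-p)$. Optional stopping for the supermartingale $Z$ now gives
$$Z(h)\ge fp\ge\frac{3rt_0f}{4(1+rt_0)}=:f_{j+1}(M,\varepsilon).\qquad∎$$

**Lemma 8.** *If all ports in $\square_3$ are removable, then, with $C_1$ depending only on $g$,*
$$\mathcal E(g\circ X)\le C_1\Big(\mathcal F+\sum_{i=1}^2\sum_{j=1}^3\Phi_j(X^i)\Big).$$

*Proof.* Let $P_j$ project onto the ports in $\square_j$. Fix $h=X^i$ and put $D=[h,S]$. Then $J=S^*D$, $\|D\|\le1$ and $|D_{xy}|\le|S_{xy}|$.

The matrices $(1-P_2)SP_1$ and $(1-P_3)S^*P_2$ involve only ports at distance at least $1/10$ from each other. Their Hilbert–Schmidt norms are therefore at most $C\mathcal F^{1/2}$, and
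$$\|JP_1-P_3S^*P_2DP_1\|_2\le C\mathcal F^{1/2}.$$
Set $F_i=\|JP_1\|_2^2=\|DP_1\|_2^2$. Taking the inner product with $JP_1$ gives
$$F_i\le\sum_{x,y,z\in B}|J_{zx}||S_{yz}||S_{yx}||h_y-h_x|+C(F_i\mathcal F)^{1/2}.$$
Terms with $y=x$ vanish. Those with $z=x$ sum to at most $\Phi_1$, those with $z=y$ to at most $\Phi_2$, and the rest to at most $\Phi_3$. Thus $F_i\le2(\Phi_1+\Phi_2+\Phi_3)+C\mathcal F$.

Finally, $\mathcal E(g\circ X)\le\|\nabla g\|_\infty^2(F_1+F_2)$, since $g$ is supported in $\square_1$. ∎

*Proof of Proposition 5.* The identity
$$(s-t)^4=4(s^3-t^3)(s-t)-3(s^2-t^2)^2$$
and polarization express $\mathcal F$ as a fixed linear combination of energies $\mathcal E(\varphi\circ X)$ with polynomial $\varphi$.

By Lemma 6 and Markov's inequality, we can choose $M$ large and $\delta_0$ small, depending only on $K$ and $a$, so that the following holds. If $\mathcal F\le\delta_0$ and $Z(X)\le\delta_0$, then with probability at least $\frac12$,
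$$N_\tau\le M,\qquad \mathcal E_\tau(g\circ X)\ge a/2,\qquad \mathcal F_\tau\le a/(4C_1).$$
On this event, Lemma 8 shows that some $\Phi_j(X^i)$ is at least $a/(24C_1)$ at time $\tau$. Lemma 7 then gives
$$Z_\tau(X)\ge f:=\min_jf_j\big(M,a/(24C_1)\big).$$
By (5), $Z(X)\ge f/2$. Take $\delta=\min\{\delta_0,f/2\}$. ∎

## 4. The conductance of a square becomes small

Let $d=2$ and fix $E\in\mathbb R$. From now on constants may depend on $\lambda$, but not on $E$ or $\mu$.

For finite sets $O\subset\Omega$, let $G^O=G^O_\Omega$ be the inverse of $H_\Omega-E$ with $V_x$ replaced by $-i\lambda$ for every $x\in O$. We call the sites of $O$ *open*. The inverse exists almost surely: the determinant is a polynomial in $(V_x)_{x\notin O}$ with top coefficient $\det(A_O+U-E-i\lambda)\ne0$.

The matrix $G=G^O$ is symmetric and satisfies $G-G^*=2i\lambda G^*1_OG$. Hence
$$S=1+2i\lambda\,1_OG^O1_O$$
is a network with port set $O$. In particular,
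$$\|1_OG^O1_O\|\le1/\lambda.\tag{12}$$
For $w\in O$, the phases $\zeta_w=(V_w+i\lambda)/(V_w-i\lambda)$ are independent, uniform, and independent of $G^O$. Since $V_w+i\lambda=-2i\lambda\zeta_w/(1-\zeta_w)$, the resolvent identity gives, for $W\subset O$,
$$G^{O\setminus W}=G^O+2i\lambda\,G^O1_W\,\zeta(1-S_{WW}\zeta)^{-1}1_WG^O.\tag{13}$$
So restoring the Cauchy potential on $W$ is exactly the closing operation (1).

Call a bond open if both its ends are open. Let $\varrho(x,y)$ be the least number of open bonds on a path from $x$ to $y$ in $\Omega$. We need the Combes–Thomas bound
$$|G^O(x,y)|\le(2/\lambda)e^{-\kappa\varrho(x,y)}\quad(x,y\in O),\qquad 4\sinh\kappa=\lambda/2.\tag{14}$$
To prove it, put $\phi=\kappa\varrho(\cdot,y)$ and $\psi=e^\phi G^O\delta_y$. The anti-Hermitian part of $e^\phi Ae^{-\phi}$ is supported on $O\times O$ and has norm at most $\lambda/2$. Pair the equation for $\psi$ with $\psi$ and take imaginary parts. This gives $\frac\lambda2\|1_O\psi\|^2\le|\psi_y|\le\|1_O\psi\|$, which proves (14). The same bound, with the same $\varrho$, holds after deleting any bonds from $A$.

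For $\ell\ge100$, an *$\ell$-block* is a translate of $\Lambda_\ell=\{1,\dots,\ell\}^2$. Its *frame* consists of its sites within distance $\sqrt\ell$ of its complement. The remaining sites form its *core*. For the network of $\Lambda_\ell$ with exactly the frame open, define
$$\sigma(\ell)=\frac1{2\ell^2}\,\mathbb E\sum_{x,y}c_{xy}|x-y|^2 .$$
By Lemma 4, opening all sites can only increase this expectation. Then (14) gives
$$\sigma(\ell)\le K_0(\lambda)\quad\text{for all }\ell.\tag{15}$$
This scale-independent bound is where $d=2$ is essential.

**Lemma 9.** *Let $\Omega$ be a square tiled by $\ell$-blocks, and let $O$ contain all their frames. Let $c^0$ be the conductances obtained after deleting the bonds between different blocks. Then*
$$\sum_{x,y\in O}|x-y|^2\,|c_{xy}-c^0_{xy}|\le C|\Omega|/\ell .$$

*Proof.* Let $u$ be an endpoint of a deleted bond, and let $y\in O$. Take a path from $u$ to $y$ with $\varrho=\varrho(u,y)$ open bonds, and suppose it visits $j$ distinct cores. It must cross the frame of each, so $\varrho\ge j\sqrt\ell/2$. Hence
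$$|u-y|\le\varrho+2j\ell\le\varrho+8\varrho^2 .$$
By (14), the coupled and decoupled resolvents satisfy $|G(u,y)|,|G^0(u,y)|\le Ce^{-c|u-y|^{1/2}}$.

We have $G-G^0=-G\Gamma G^0$, where $\Gamma$ is the adjacency matrix of the at most $2|\Omega|/\ell$ deleted bonds. Also $|c_{xy}-c^0_{xy}|\le4\lambda|G(x,y)-G^0(x,y)|$. Each deleted bond therefore contributes at most a constant to the sum. ∎

**Proposition 10.** *For every $a>0$ there is $\ell^*(\lambda,a)$ such that, for all $E$ and $\mu$, some $\ell\in[100,\ell^*]$ satisfies $\sigma(\ell)+1/\ell\le2a$.*

*Proof.* Let $\delta$ be given by Proposition 5 for the parameters $K_0+1$ and $\frac a4\int|\nabla g|^2$. Suppose that $\sigma(\ell)\ge a$.

Put $L=n\ell$ and tile $\Lambda_L$ by $n^2$ $\ell$-blocks. Open their frames and the frame of $\Lambda_L$. Declare the ports outside the frame of $\Lambda_L$ removable, and set $X_x=x/L$. All ports in $\square_3$ are then removable.

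The decoupled network of Lemma 9 is a direct sum over blocks. Only $O(n^{3/2})$ blocks meet the large frame. The others give independent copies of the network defining $\sigma(\ell)$. In every block, $\frac12\sum c^0_{xy}|x-y|^2\le\ell^4$.

Let $n\to\infty$ with $\ell$ fixed. By the law of large numbers for bounded variables, the following limits hold in $L^2$, uniformly in $E$ and $\mu$:
$$\mathcal E^0(X)\to\sigma(\ell),\qquad \mathcal E^0(g\circ X)\to\tfrac12\sigma(\ell)\int|\nabla g|^2,\qquad \mathcal F^0\to0 .$$
For the middle limit, a block at position $p$ contributes $n^{-2}\nabla g(p)\cdot\mathcal A\nabla g(p)+O_\ell(n^{-3})$, where
$$\mathcal A=\frac1{2\ell^2}\sum c^0_{xy}(x-y)(x-y)^T .$$
For the independent copies, $\mathbb E\operatorname{tr}\mathcal A=\sigma(\ell)$. Since $g$ is radial, $\int\nabla g\,\nabla g^T$ is a multiple of the identity.

By Lemma 9, the three quantities for the coupled network differ from the decoupled ones by at most $C/\ell$. Take $\ell\ge\ell_0(\lambda,a)$, and then $n=n(\ell,\lambda,a)$ large. The hypotheses of Proposition 5 hold with probability at least $\frac12$, and $\mathbb E\,\mathcal E(X)\le\sigma(\ell)+\delta/4$.

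Closing all removable ports produces the network defining $\sigma(L)$. Therefore
$$\sigma(n\ell)=\mathbb E\,\mathcal E(X)-\mathbb EZ(X)\le\sigma(\ell)-\delta/4 .$$
Start from $\ell_0\ge\max\{100,1/a\}$ and iterate. The sequence of scales does not depend on $E$ or $\mu$. By (15), we reach $\sigma<a$ within $4K_0/\delta+1$ steps. ∎

## 5. From small conductance to localization

Write $\mathbb E_W$ for the average over $(V_w)_{w\in W}$.

**Lemma 11.** *For $W\subset O\subset\Omega$, $Q\subset\Omega$ and $y\in\Omega$,*
$$\|1_QG^O\delta_y\|^{1/2}\le\mathbb E_W\|1_QG^{O\setminus W}\delta_y\|^{1/2},\tag{16}$$
$$\mathbb E_W\|1_QG^{O\setminus W}\delta_y\|^{1/2}\le\|1_QG^O\delta_y\|^{1/2}+C\big(\|1_QG^O1_W\|_2\,\|1_WG^O\delta_y\|\big)^{1/2}.\tag{17}$$
*The constant does not depend on the sets.*

*Proof.* Replacing $\zeta$ by $z\zeta$, with $|z|=1$, preserves its law. By (13), the vector $1_QG^{O\setminus W}\delta_y$ becomes
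$$F(z)=1_QG^O\delta_y+zP(1-zD)^{-1}b,$$
where $P=2i\lambda1_QG^O1_W\zeta$, $D=S_{WW}\zeta$ and $b=1_WG^O\delta_y$.

Since $\|D\|\le1$, the rational function $F$ is holomorphic in the unit disc and has at most simple poles on the circle. Subharmonicity of $\|F\|^{1/2}$ gives (16).

For a unit vector $u$, the function $f(z)=\langle u,(1-zD)^{-1}u\rangle$ has positive real part in the disc, and $f(0)=1$. As $|f|^{1/2}\le\sqrt2\operatorname{Re}f^{1/2}$, the mean of $|f|^{1/2}$ over the circle is at most $\sqrt2$. This is Kolmogorov's argument. Polarization and scaling give, for all vectors $u$,
$$\int_{|z|=1}|\langle u,(1-zD)^{-1}b\rangle|^{1/2}\,|dz|\le C(\|u\|\|b\|)^{1/2}.$$
Take $u=P^*\chi$, with $\chi$ a standard complex Gaussian vector, and average over $\chi$. We have $\mathbb E|\langle\chi,v\rangle|^{1/2}=c\|v\|^{1/2}$ for an absolute constant $c>0$, and $\mathbb E\|P^*\chi\|^{1/2}\le\|P\|_2^{1/2}$. This proves (17). ∎

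*Proof of Theorem 1(a).* Apply (17) with $O=W=\{x,y\}$ and $Q=\{x\}$, and use (12). This gives the a priori bound
$$\mathbb E|G^\emptyset(x,y)|^{1/2}\le C.\tag{18}$$
Tile $\mathbb Z^2$ by $\ell$-blocks, with $\ell$ chosen below. Fix $y$, and for each block $Q\subset\Omega$ put
$$t(Q)=\mathbb E\|1_QG^Q\delta_y\|^{1/2}.$$
By (16) and (18), $t(Q)\le C\ell^2$.

Let $Q^{(j)}$ be the square of $(2j+1)^2$ blocks centred at $Q$, and suppose $Q^{(3)}\subset\Omega\setminus\{y\}$. Put $W=Q^{(3)}\setminus Q^{(1)}$, a union of 40 blocks, and let $G=G^{Q\cup W}$.

Let $\Gamma$ be the adjacency matrix of the bonds joining $Q^{(2)}$ to its complement. Let $G^0$ be $G$ with these bonds deleted. Then $\Gamma=1_W\Gamma1_W$, $\|\Gamma\|\le4$ and $1_QG^0\delta_y=0$. The variables
$$T=\|1_QG^01_W\|_2,\qquad Y=\|1_WG^0\delta_y\|$$
are independent, because they depend on the potential inside and outside $Q^{(2)}$ respectively.

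The identities $G^0-G=G^0\Gamma G=G\Gamma G^0$, together with (12) for $G$ and $G^0$, give
$$\|1_QG1_W\|_2\le CT,\qquad C^{-1}Y\le\|1_WG\delta_y\|\le CY,\qquad \|1_QG\delta_y\|\le CTY .$$
Using (17), independence, and then (16), we obtain
$$t(Q)\le C\,\mathbb ET^{1/2}\,\mathbb EY^{1/2}\le C\,\mathbb ET^{1/2}\sum_{Q'\subset W}\mathbb E\|1_{Q'}G\delta_y\|^{1/2}\le C\,\mathbb ET^{1/2}\max_{Q'\subset W}t(Q').\tag{19}$$
The constants here do not depend on $\ell$.

To estimate $T$, let $h_x=\max\{0,1-\operatorname{dist}(x,Q)/\ell\}$. Consider the network of $Q^{(2)}$ in which $Q$ and $Q^{(2)}\setminus Q^{(1)}$ are open. In this network, $4\lambda^2T^2=\mathcal E(h)$.

By Lemma 4, opening the frames of the eight remaining blocks can only increase the mean energy. The function $h$ is $\ell^{-1}$-Lipschitz and is constant on each fully open block. So Lemma 9 gives
$$4\lambda^2\,\mathbb ET^2\le8\sigma(\ell)+C/\ell .$$
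By Proposition 10, we can choose $\ell\le\ell^*(\lambda)$ so that (19) becomes
$$t(Q)\le\tfrac12\max_{Q'\subset W}t(Q').$$

Let $r=\min\{|x-y|,\operatorname{dist}(x,\Omega^c)\}$. If $r\le10\ell$, the claim follows from (18). Otherwise, start at the block $Q\ni x$. The last inequality can be iterated at least $r/(5\ell)-2$ times, so $t(Q)\le C\ell^2\,2^{-r/(5\ell)}$.

Finally, apply (17) with $O=W=Q$ and with the projection onto $\{x\}$. By (12), this gives $\mathbb E|G^\emptyset(x,y)|^{1/2}\le Ct(Q)$. Since $\ell\le\ell^*(\lambda)$, part (a) follows. ∎

*Proof of the rest of Theorem 1.* We use the standard spectral averaging argument; compare [5, Chapter 7].

Fix $x\ne y$ in a finite set $\Omega$, and let $\nu$ be the spectral measure of $H_\Omega$ at $\delta_x$. Averaging its Borel transform over $V_x$ replaces $V_x$ by $-i\lambda$. Hence
$$\mathbb E_{\{x\}}\,\nu(dE)=\frac\lambda\pi\,|G^{\{x\}}(x,x)|^2\,dE .$$
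In particular, $\nu$ almost surely gives no mass to the spectrum of $H_{\Omega\setminus\{x\}}$. The spectral measure of the pair $\delta_y,\delta_x$ is therefore $u(E)\nu(dE)$, where
$$u(E)=-\langle\delta_y,(H_{\Omega\setminus\{x\}}-E)^{-1}A_\Omega\delta_x\rangle=\frac{G^{\{x\}}(x,y)}{G^{\{x\}}(x,x)}$$
does not depend on $V_x$.

Cauchy–Schwarz in each eigenspace gives $\int|u|^2d\nu\le1$. By the Hölder and Jensen inequalities, followed by (12) and (16),
$$\mathbb E\int_I|u|\,d\nu\le\Big(\mathbb E\int_I|u|^{1/2}d\nu\Big)^{2/3}\le C\Big(\int_I\mathbb E|G^\emptyset(x,y)|^{1/2}dE\Big)^{2/3}.$$
As $\Omega\uparrow\mathbb Z^2$, $H_\Omega\to H$ in the strong resolvent sense. Total variation on an open interval is lower semicontinuous under weak convergence of measures. So (a) and Fatou's lemma give (b), after decreasing $\gamma$.

By (b), almost surely, for all $x$ and all bounded $I$,
$$\sum_ye^{\gamma|x-y|/2}\sup_{|f|\le1}|\langle\delta_y,f(H)1_I(H)\delta_x\rangle|<\infty .$$
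The orbit $e^{-itH}1_I(H)\delta_x$ is thus precompact, and the RAGE theorem gives pure point spectrum. Taking $f=1_{\{E\}}$ shows that the vectors $1_{\{E\}}(H)\delta_x$ decay exponentially. They span a dense subspace, which proves (c).

If $\mu$ has a positive moment, then for some $p>0$,
$$\mathbb E\|1_{\{|H|\ge R\}}\delta_0\|^2\le\mathbb E\min\{1,\|H\delta_0\|^2/R^2\}\le C_\mu R^{-p}.$$
Use (b) on $(-R,R)$ and Cauchy–Schwarz on its complement, with $R=e^{\gamma|x-y|/2}$. This proves the last assertion. ∎

## 6. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* Let $\Lambda\subset\mathbb Z^d$ be a cube and $\eta>0$. Attach two ports to each site, and let $P$ map the two ports at $x$ to $\sqrt\eta\,\delta_x$ and $\sqrt\lambda\,\delta_x$. Put
$$G=(A_\Lambda+U-E-i\eta-i\lambda)^{-1}.$$
As in Section 4, $1+2iP^TGP$ is a network. Closing the second port at every site gives $1+2i\eta(H_\Lambda-E-i\eta)^{-1}$. Lemma 4, applied to the coordinate functions $x_j$, yields
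$$\eta^2\,\mathbb E\sum_j\|[x_j,(H_\Lambda-E-i\eta)^{-1}]\|_2^2\le(\eta+\lambda)^2\,\mathbb E\sum_j\|[x_j,G]\|_2^2.\tag{20}$$
Set
$$\mathcal M(t)=|\Lambda|^{-1}\,\mathbb E\sum_j\|[x_j,e^{-itH_\Lambda}]\|_2^2 .$$
By Duhamel's formula, the corresponding quantity for $A_\Lambda+U$ is at most $2dt^2$. Integrating (20) over $E$ and using Plancherel's theorem gives
$$\eta^2\int_0^\infty e^{-2\eta s}\mathcal M(s)\,ds\le(\eta+\lambda)^2\int_0^\infty e^{-2(\eta+\lambda)s}\,2d\,s^2\,ds\le\frac d{2\lambda}.$$
The Leibniz rule gives $\mathcal M(t)\le2\mathcal M(s)+2\mathcal M(t-s)$. Taking $\eta=1/t$ for $t>0$, we obtain
$$\mathcal M(t)\le\frac4t\int_0^t\mathcal M(s)\,ds\le\frac{2e^2d\,t}\lambda\le\frac{15d\,t}\lambda .$$
The function $\mathcal M$ is even. Restrict the sum defining it to pairs of sites at distance at most $R$, and let $\Lambda\uparrow\mathbb Z^d$, using strong resolvent convergence and translation invariance. Then let $R\to\infty$. ∎

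*Proof of Corollary 3.* We use the following case of the theorem of von Dreifus and Klein [17], combined with the Wegner estimate.

> For $m,b'>0$ there is $L_0(m,b')$ with this property. Let an i.i.d. potential on $\mathbb Z^2$ have density bounded by $b'$, and let $E\in\mathbb R$. Suppose that for some $L\ge L_0$, with probability at least $1-L^{-10}$, the Green function of $[-L,L]^2$ at $E$ satisfies $|G(0,y)|\le e^{-mL}$ whenever $|y|_\infty=L$. Then in a deterministic neighbourhood of $E$ the spectrum is almost surely pure point, with exponentially decaying eigenfunctions.

Fix $n\in\mathbb N$ and $\rho\in\mathcal D_b$. Let $\rho_\lambda\in\mathcal D_b$ be the convolution of $\rho$ with the Cauchy density of width $\lambda$. Then $\rho_\lambda\to\rho$ in $L^1$ as $\lambda\to0$.

If $\omega_0$ has density $\rho_\lambda$ and $\beta\ge1/n$, the law of $\beta\omega_0$ has the Cauchy law of width $\lambda/n$ as a convolution factor. Theorem 1(a) and Markov's inequality therefore give $m>0$ and $L\ge L_0(m,nb)$ for which the event above has probability at least $1-\frac12L^{-10}$. The same $m$ and $L$ work for every $E$ and every $\beta\ge1/n$.

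Each such event depends on only $(2L+1)^2$ variables. So the criterion holds, for all these $E$ and $\beta$, for every density in some ball of $\mathcal D_b$ around $\rho_\lambda$. Thus the densities giving localization at all energies and all $\beta\ge1/n$ contain a dense open subset of $\mathcal D_b$. Intersect over $n$ and apply Baire's theorem. ∎

## References

1. E. Abrahams, P. W. Anderson, D. C. Licciardello, T. V. Ramakrishnan, *Scaling theory of localization: absence of quantum diffusion in two dimensions*, Phys. Rev. Lett. 42 (1979).
2. B. Simon, *Schrödinger operators in the twenty-first century*, in Mathematical Physics 2000, Imperial College Press.
3. J. Fröhlich, T. Spencer, *Absence of diffusion in the Anderson tight binding model for large disorder or low energy*, Comm. Math. Phys. 88 (1983).
4. M. Aizenman, S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Comm. Math. Phys. 157 (1993).
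5. M. Aizenman, S. Warzel, *Random Operators*, AMS, 2015.
6. E. Hamza, A. Joye, G. Stolz, *Dynamical localization for unitary Anderson models*, arXiv:0903.0028.
7. J. Ding, C. Smart, *Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice*, Invent. Math. 219 (2020).
8. L. Li, S. Liu, L. Zhang, *Localization near the edge for the lattice Anderson–Bernoulli model in general dimension*, arXiv:2609.30209.
9. L. Erdős, M. Salmhofer, H.-T. Yau, *Quantum diffusion for the Anderson model in the scaling limit*, Ann. Henri Poincaré 8 (2007).
10. A. Black, R. Drogin, F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, preprint, 2025.
11. *Quantum diffusion and the block-size crossover in the block Anderson model*, arXiv:2611.00598.
12. S. Fishman, D. R. Grempel, R. E. Prange, *Chaos, quantum recurrences, and Anderson localization*, Phys. Rev. Lett. 49 (1982).
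13. S. Pilgram, P. Samuelsson, H. Förster, M. Büttiker, *Full counting statistics for voltage and dephasing probes*, arXiv:cond-mat/0512276.
14. *The $\mathbb H^{2|2}$-model and the Anderson model with Cauchy potential: similarities and a conjectured relation*, arXiv:2611.27863.
15. M. Aizenman, J. Schenker, R. Friedrich, D. Hundertmark, *Finite-volume fractional-moment criteria for Anderson localization*, Comm. Math. Phys. 224 (2001).
16. M. Aizenman, A. Elgart, S. Naboko, J. Schenker, G. Stolz, *Moment analysis for localization in random Schrödinger operators*, Invent. Math. 163 (2006).
17. H. von Dreifus, A. Klein, *A new proof of localization in the Anderson tight binding model*, Comm. Math. Phys. 124 (1989).
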